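\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\Om}{\Omega}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator*{\esssup}{ess\,sup}

\title[Random Pad\'e approximants]{A necessary and sufficient condition for convergence of the zeros and poles of random Pad\'e approximants}
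\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F=\sum \xi_jz^j$, where the $\xi_j$ are i.i.d.\ non-degenerate complex random variables. We prove that the zeros and poles of the diagonal Pad\'e approximants of $F$ equidistribute on the unit circle almost surely if and only if $\E\log(1+|\xi_0|)<\infty$. This establishes the behaviour observed numerically by Froissart in 1969, for every coefficient law for which it is true. The convergence also holds off the diagonal and in the presence of a deterministic signal. For the first row of the Pad\'e table it is the theorem of Ibragimov and Zaporozhets.

We prove the same criterion for Cauchy transforms of random orthogonal series on an arbitrary non-polar compact set $K$. Here the limit is the equilibrium measure of $K$, and the approximants converge in capacity outside $K$ at the rate found by Stahl for functions with branch points. The poles converge in probability if and only if $\p(|\xi_0|>e^n)=o(n^{-1})$. The main tool is a bound on the number of exponentially small singular values of a random matrix, valid whenever each entry keeps some randomness given the entries above it and to its left.
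\end{abstract}

\maketitle

\section{Introduction}

Given a formal power series $F$ and integers $m,n\ge0$, there are polynomials $P$ and $Q\ne0$, of degrees at most $m$ and $n$, such that
\begin{equation}\label{E:pade}
QF-P=O(z^{m+n+1}).
\end{equation}
The rational function $[m/n]=P/Q$ does not depend on the choice of solution, and is called the \textbf{Pad\'e approximant} of type $(m,n)$. Let $\xi_0,\xi_1,\dots$ be i.i.d.\ complex random variables. We always take them to be non-degenerate, meaning not almost surely constant. This paper is about the location of the zeros and poles of $[m/n]$ when $F=\sum\xi_jz^j$.

\medskip

The approximant $[m/0]$ is the Kac polynomial. Ibragimov and Zaporozhets \cite{IZ} proved that its zeros almost surely equidistribute on the unit circle exactly when
\begin{equation}\label{E:as}
\E\log(1+|\xi_0|)<\infty .
\end{equation}
Following work of Kabluchko and Zaporozhets \cite{KZ} and Bloom and Dauvergne \cite{BD}, Dauvergne \cite{D} extended this criterion to sums $G_m=\sum_{j\le m}\xi_jp_j$ of orthonormal polynomials on a general compact set. There, convergence in probability is equivalent to
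\begin{equation}\label{E:prob}
\p(|\xi_0|>e^n)=o(n^{-1}).
\end{equation}
See \cite{BBL} for results in several variables. In all of this work the random polynomial is linear in the $\xi_j$, so its values can be bounded below by small ball estimates for sums of independent variables.

\medskip

Linearity is lost when $n>0$. The coefficients of $Q$ are then $n\times n$ minors of a random Toeplitz matrix. Nonetheless, Froissart \cite{F} found in numerical experiments that the unit circle still appears. When noise is added to the Taylor coefficients of a rational function, a few poles of $[n/n]$ stay near the true poles, while the others gather near the circle, accompanied by zeros. This observation is the basis of Pad\'e methods for separating signal from noise \cite{Be,BP}. The closest rigorous results that we know of are the following.

\medskip

Gilewicz and Pindor \cite{GP} analyzed approximants of fixed order to rational functions with small noise. Barone \cite{Ba1} showed that for complex Gaussian noise the expected distribution of the poles concentrates on the circle, and later treated spherically distributed coefficient vectors \cite{Ba2}. Dostoglou and Valettas \cite{DV} considered independent coefficients with bounded first moments and bounded densities. They proved clustering of the zeros of $[m/n]$ when $n$ is small compared to $m$, and described the poles when $m$ is fixed. None of these results covers the diagonal for a law with atoms, such as $\xi_j=\pm1$.

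\medskip

The deterministic theory does not settle the question either. Diagonal approximants converge in capacity for single-valued functions with a polar singular set \cite{N,Pom}. Stahl \cite{S} allowed branch points, and showed that the poles follow the equilibrium measure of a cut of minimal capacity. His theorem, like that of Gonchar and Rakhmanov \cite{GR}, uses analytic continuation across the cut and a symmetry property of the cut. For general holomorphic functions, even convergence in capacity can fail \cite{L,Rak}.

\medskip

We show that \eqref{E:as} is the exact condition for Froissart's phenomenon, and that this remains true for the general compact sets and measures of \cite{D}.

\subsection{Main Results}

For a rational function $r$, let $Z(r)$ and $\Pi(r)$ be the measures that count its zeros and its poles in $\C$, with multiplicity. Convergence of measures is weak convergence. Let $\lambda$ be the uniform probability measure on the unit circle $\T=\partial\D$. We say that $\phi_n\to\phi$ \textbf{in capacity} in a domain if $\capa\{z\in X:|\phi_n(z)-\phi(z)|>\ep\}\to0$ for every $\ep>0$ and every compact subset $X$ of that domain.

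\begin{theorem}[The Pad\'e table]\label{T:table}
Let $F_0$ be meromorphic in $\D$, with $n_*<\infty$ poles counted with multiplicity, none of them at $0$. Let $F=F_0+\sum_{j\ge0}\xi_jz^j$. If \eqref{E:as} holds, then almost surely the following is true along every sequence of pairs $(m,n)$ with $m\to\infty$, $n\ge n_*$ and $n=O(m)$.
\begin{enumerate}[label=(\roman*)]
\item $\frac1mZ([m/n])\to\lambda$. If $n/m$ is bounded away from $0$, then also $\frac1n\Pi([m/n])\to\lambda$.
\item $|F-[m/n]|^{1/(m+n)}\to|z|$ in capacity in $\D$.
\end{enumerate}
If \eqref{E:as} fails, then $\frac1n\Pi([n/n])$ does not converge almost surely to $\lambda$.
\end{theorem}

For general compact sets it is natural to expand at infinity. To a formal series $f=\sum_{j\ge0}c_jz^{-j-1}$ we associate the linear functional $L$ on polynomials with $L(z^j)=c_j$. The $n$th diagonal Pad\'e approximant of $f$ is $\pi_n=P_n/Q_n$, where $P_n,Q_n$ are polynomials, $Q_n\ne0$, $\deg Q_n\le n$, and
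\begin{equation}\label{E:pade-inf}
Q_nf-P_n=O(z^{-n-1}).
\end{equation}
Equivalently, $L(Q_nv)=0$ for all polynomials $v$ with $\deg v<n$, and $P_n$ is the polynomial part of $Q_nf$.

\medskip

Let $\tau$ be a probability measure with non-polar compact support $K$, and let $p_j=a_jz^j+\cdots$, $a_j>0$, be its orthonormal polynomials. We assume that $\tau$ is \textbf{regular}, that is, $a_j^{1/j}\to1/\capa K$. Write $\mu_K$ for the equilibrium measure of $K$, $U(K)$ for the unbounded component of $\C\setminus K$, and $g$ for the Green function of $U(K)$ with pole at infinity. Let $f_0$ be a deterministic function which is meromorphic in $U(K)\cup\{\infty\}$ and vanishes at $\infty$. Set
\begin{equation}\label{E:f}
f=f_0+\sum_{j\ge0}\xi_jq_j,\qquad q_j(z)=\int\frac{\overline{p_j(x)}}{z-x}\,d\tau(x)=\frac1{a_jz^{j+1}}+\cdots .
\end{equation}
This always defines a formal series. Its random part is the Cauchy transform of the white noise $\sum\xi_j\overline{p_j}\,d\tau$. For $\tau=\lambda$ we have $q_j=z^{-j-1}$.

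\begin{theorem}[Almost Sure Convergence]\label{T:as}
Let $f$ be given by \eqref{E:f}. Then $\frac1n\Pi(\pi_n)\to\mu_K$ almost surely if and only if \eqref{E:as} holds. In that case, almost surely, $f$ is meromorphic in $U(K)$, $\frac1nZ(\pi_n)\to\mu_K$, and
\begin{equation}\label{E:rate}
|f-\pi_n|^{1/2n}\to e^{-g}\quad\text{in capacity in }U(K).
\end{equation}
\end{theorem}

\begin{theorem}[Convergence in Probability]\label{T:p}
Let $f$ be given by \eqref{E:f}. Then $\frac1n\Pi(\pi_n)\to\mu_K$ in probability if and only if \eqref{E:prob} holds.
\end{theorem}

The sufficiency in Theorem \ref{T:as} comes from a general statement which needs neither independence nor an orthogonal expansion.

\begin{definition}
Let $\rho,\theta>0$. A complex random variable is \textbf{$(\rho,\theta)$-spread} given a $\sigma$-algebra $\mathcal F$ if, almost surely, its conditional law given $\mathcal F$ assigns mass at most $1-\theta$ to every open disc of radius $\rho$.
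\end{definition}

This property is preserved by shrinking $\mathcal F$, and by adding an $\mathcal F$-measurable variable. Every non-degenerate variable is spread, for some $\rho$ and $\theta$, given any $\sigma$-algebra independent of it.

\begin{theorem}\label{T:general}
Let $f=\sum c_jz^{-j-1}$ be a random series in which $c_j$ is $(\gamma_j,\theta)$-spread given $c_0,\dots,c_{j-1}$, where $\gamma_j^{1/j}\to\gamma\in(0,\infty)$. Almost surely, the following holds for every compact set $K$ of capacity $\gamma$. If $f$ converges near $\infty$ and extends meromorphically to $U(K)$, then
$$
\tfrac1n\Pi(\pi_n)\to\mu_K,\qquad\tfrac1nZ(\pi_n)\to\mu_K,
$$
and \eqref{E:rate} holds.
\end{theorem}

These are the conclusions of Stahl's theorem. Randomness replaces both the continuation across $K$ and the symmetry of $K$.

\subsection{Examples}

\begin{example}[Noisy moments]
If $K\subset\mathbb R$ and $f_0=0$, then $Q_n$ is the $n$th orthogonal polynomial for the random complex measure $G_{2n}\,d\tau$. Its zeros need not be real, but under \eqref{E:as} they equidistribute according to $\mu_K$. For $K=[-1,1]$ the limit is the arcsine law.
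\end{example}

\begin{example}[Noise selects the cut]
Let $K$ be a smooth Jordan arc from $-1$ to $1$, let $\tau$ be normalized arc length, and let $f_0=\log\frac{z+1}{z-1}$ with its cut along $K$. The approximants of $f_0$ have their poles at the zeros of the Legendre polynomials, whatever $K$ is. After bounded noise of any amplitude is added as in \eqref{E:f}, the limiting distribution of the poles is $\mu_K$.
\end{example}

\begin{example}[Dependent coefficients]
Theorem \ref{T:general} applies with $K=\T$ when $(c_j)$ is a Markov chain on a finite subset of $\C$ whose initial and transition probabilities are all less than $1$. It also applies to $e^f-1$, where $f$ is given by \eqref{E:f} with $f_0=0$ and \eqref{E:as} holds.
\end{example}

\subsection{Remarks about the scope of the theorems}

(i) Theorem \ref{T:table}(ii) also accounts for the pairing that Froissart observed inside the disc. A set of small capacity misses most of the circles with a given centre. On such circles Rouch\'e's theorem shows that the number of zeros minus the number of poles enclosed is the same for $[m/n]$ as for $F$. So every true pole attracts a pole of the approximant, and extra poles come with extra zeros.

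\medskip

(ii) Some restriction on $(m,n)$ is needed. The denominator of $[0/n]$ is a Taylor polynomial of $1/F$, so it feels the zeros of $F$ in $\D$. Similarly, $[m/0]$ feels the poles of $F_0$.

\medskip

(iii) We prove nothing about local statistics, or about uniform convergence of subsequences. We also do not treat multipoint approximants, where an external field appears.

\subsection*{Organization of the paper and a brief discussion of the proofs}

Section \ref{S:prelim} collects facts from potential theory, and Section \ref{S:det} contains two deterministic criteria. The first idea there comes from \cite{D}: one should look at many near-leading coefficients, since the leading one can vanish. If the poles fail to equidistribute, then $Q$ is exponentially close to a polynomial with $\de n$ fewer free parameters. The low-degree multiples of that polynomial then give a nearby Toeplitz or Hankel matrix a positive proportion of exponentially small singular values. A link between small singular values and spurious poles is familiar in numerical analysis \cite{GGT}. It follows that we never need a particular determinant to be nonzero.

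\medskip

In Section \ref{S:suff} we show that such singular values are rare, and deduce sufficiency. We expose the matrix one row and one column at a time and track a regularized determinant. Exposure arguments of this kind are used for matrices with independent entries in \cite{SSS}. In our setting each step brings just one usable random variable, and so it can fail with constant probability. A monotonicity property of the determinant shows that few failures are costly. The passage from determinants to capacity is in the spirit of P\'olya \cite{Pol}. Section \ref{S:nec} proves necessity, using two lemmas from \cite{D} that produce one dominant coefficient.

\subsection*{Notation}
We write $\cP_n$ for the polynomials of degree at most $n$, $\|\cdot\|_X$ for the supremum norm on $X$, and $\hat K=\C\setminus U(K)$. The open disc with centre $z_0$ and radius $t$ is $D(z_0,t)$.

\section{Preliminaries}\label{S:prelim}

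\subsection{Potential theory}
The facts in this paragraph can be found in \cite[Chapters 3--5]{R}. We extend the Green function to $\C$ by $g(z)=\int\log|z-x|\,d\mu_K(x)-\log\capa K$. It is subharmonic and nonnegative, and it is harmonic on $U(K)$. It vanishes on $\Int\hat K$, and on $\partial\hat K$ outside a polar set. The Bernstein--Walsh inequality says that
\begin{equation}\label{E:BW}
|v|\le\|v\|_Ke^{ng}\qquad\text{for }v\in\cP_n.
\end{equation}
A monic polynomial of degree $j$ has norm at least $(\capa K)^j$ on $K$. In the other direction, the Fekete polynomial $T_j$ of $K$ is monic of degree $j$, has its zeros in $K$, and satisfies
\begin{equation}\label{E:fekete}
\|T_j\|_K\le(\capa K)^je^{o(j)}.
\end{equation}
We set $T_0=1$, and let $T_1$ be a monic linear polynomial vanishing at a point of $K$. Uniformly over $x_1,\dots,x_j\in K$,
\begin{equation}\label{E:vdm}
\prod_{i<l}|x_i-x_l|\le(\capa K)^{j^2/2}e^{o(j^2)}.
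\end{equation}
Capacity is continuous along decreasing sequences of compact sets. Adding a polar set to $K$ changes neither $\capa K$ nor $\mu_K$.

\subsection{Limits of holomorphic functions}
Let $h_N$ be holomorphic in a domain, with $u_N=\frac1N\log|h_N|$ locally uniformly bounded above. A subsequence of $u_N$ either converges in $L^1_{loc}$ to a subharmonic function $u$, or tends locally uniformly to $u\equiv-\infty$. Along that subsequence, \textbf{Hartogs' lemma} gives $\limsup\max_X(u_N-\phi)\le\max_X(u-\phi)$ for compact $X$ and continuous $\phi$ \cite[Theorem 4.1.9]{H}. If $u\not\equiv-\infty$, then $\frac1N$ times the zero counting measure of $h_N$ converges vaguely to $\frac1{2\pi}\Delta u$.

\begin{lemma}\label{L:cap}
If $u$ is harmonic, then $u_N\to u$ in capacity.
\end{lemma}

\begin{proof}
On a relatively compact open set write $h_N=r_N\tilde h_N$, where $\tilde h_N$ has no zeros and $r_N$ is the monic polynomial formed from the zeros of $h_N$ in that set. Then $\deg r_N=o(N)$, so the harmonic functions $\frac1N\log|\tilde h_N|$ converge locally uniformly to $u$. Also $\frac1N\log|r_N|\le o(1)$, and the set $\{|r_N|\le e^{-\ep N}\}$ is empty or has capacity $\exp(-\ep N/\deg r_N)\to0$.
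\end{proof}

Within a bounded region, the union of two sets of small capacity has small capacity \cite[Theorem 5.1.4]{R}. So convergence in capacity is preserved under sums. The next lemma says that a factor of low degree cannot make a polynomial much smaller.

\begin{lemma}\label{L:product}
Let $K$ be a non-polar compact set, and let $Q_N\in\cP_{d_N}$ with $d_N/N\to\beta$. Suppose that $\frac1N\log|Q_N|\to u$ in $L^1_{loc}(\C)$ and that $\esssup_{\C}(u-\beta g)\ge0$. For all $\ep,R>0$ there is $\de>0$ such that, for large $N$,
$$
\|Q_Nh\|_K\ge e^{-\ep N}\|h\|_{D(0,R)}\qquad\text{for all }h\in\cP_{\floor{\de N}}.
$$
\end{lemma}

\begin{proof}
Choose a bounded set $X$ of positive area on which $u>\beta g-\ep/4$. After increasing $R$ we may assume $X\subset D(0,R)$. For large $N$ we have $\frac1N\log|Q_N|>\beta g-\ep/2$ on a subset $X_N\subset X$ of at least half the area. Let $h\in\cP_k$ have zeros $z_l$ and norm $1$ on $D(0,R)$. Then
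\begin{equation}\label{E:lower}
|h(z)|\ge\prod_l\frac{|z-z_l|}{R+|z_l|}.
\end{equation}
Hence the integral of $\log|h|$ over $X_N$ is at least $-Ck$, and $|h(z)|\ge e^{-C'k}$ at some $z\in X_N$. Applying \eqref{E:BW} at this point gives $\|Q_Nh\|_K\ge\exp(-\ep N/2-C''k-o(N))$. The constants do not depend on $N$, $k$ or $h$.
\end{proof}

\section{Two deterministic convergence statements}\label{S:det}

\subsection{Power series}

Let $F$ be meromorphic in $\D$ with $n_*<\infty$ poles, none at $0$. Let $B$ be the polynomial of degree $n_*$ vanishing at these poles, with $B(0)=1$. Write $\tilde F=BF=\sum c_jz^j$, put $c_j=0$ for $j<0$, and let $\cT_{m,n}$ be the Toeplitz matrix $(c_{m+i-j})_{1\le i,j\le n}$. Note that $|c_j|\le e^{o(j)}$.

\begin{theorem}\label{T:det-table}
Suppose that for each $\ep>0$ the number of singular values of $\cT_{m,n}$ that are at most $e^{-\ep N}$ is $o(N)$, uniformly over $\sqrt N\le m\le N$ and $n\le N$. Then (i) and (ii) of Theorem \ref{T:table} hold for $F$, along every sequence allowed there.
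\end{theorem}

We first show that a polynomial cannot make many more coefficients of $Q\tilde F$ small than its degree permits.

\begin{lemma}\label{L:gap}
Assume the hypothesis of Theorem \ref{T:det-table} and fix $\ep,\de>0$. Let $N$ be large, $0\le l,d\le N$, and $Q\in\cP_d$ with $\|Q\|_\T\ge1/2$. Then some Taylor coefficient of $Q\tilde F$ with index in $(l,l+d+\de N]$ exceeds $e^{-\ep N}$ in modulus.
\end{lemma}

\begin{proof}
Suppose that this fails along a sequence. Rescale so that $\|Q\|_\T=1$; the coefficients in question are then at most $2e^{-\ep N}$. Pass to a subsequence on which $d/N\to\beta$ and $\frac1N\log|Q|\to u$. By Hartogs' lemma, $u\ge0$ at some point of $\T$. The Green function $g=\log^+|z|$ is continuous, so the submean inequality at that point gives $\esssup(u-\beta g)\ge0$. By Lemma \ref{L:product} there is $0<\de'<\min(\de,1)/3$ such that, with $k=\floor{\de'N}$,
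$$
\|Qh\|_\T\ge e^{-\ep N/2}\|h\|_\T\qquad\text{for all }h\in\cP_k.
$$
The coefficients of $Qh\tilde F$ with index in $(l+k,l+d+\de N]$ are at most $2(k+1)e^{-\ep N}\|h\|_\T$. The matrix $\cT_{l+k+1,\,d+k+1}$ maps the coefficient vector of $Qh$ to the first $d+k+1$ of them. It therefore has at least $k+1$ singular values below $e^{-\ep N/3}$. This contradicts the hypothesis at scale $2N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:det-table}]
Put $N=m+n$. By passing to subsequences we may assume that $m/N\to\alpha>0$ and $n/N\to\beta$. Choose a solution of \eqref{E:pade} with $\|Q\|_\T=1$ in which $P$ and $Q$ have no common zero except possibly $0$. This can be done because a common factor that does not vanish at $0$ may be cancelled. Write
$$
Q\tilde F=\tilde P+z^{N+1}H,\qquad\tilde P=BP\in\cP_{m+n_*}.
$$
Since $m+n_*\le N$, the coefficients of $\tilde P$ and $H$ are coefficients of $Q\tilde F$, and the coefficients of $Q\tilde F$ with index in $(m+n_*,N]$ vanish. Consider the four functions
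$$
Q(z),\qquad z^nQ(1/z),\qquad z^{m+n_*}\tilde P(1/z),\qquad H(z).
$$
Each of them is at most $e^{o(N)}$, locally uniformly in $\D$. We claim that for each of them $\frac1N\log|\cdot|\to0$ in $L^1_{loc}(\D)$.

If not, then some subsequential limit is negative at $0$, by the maximum principle. Hartogs' lemma and Cauchy's estimates on a small circle then give $\ep>0$ and $0<\de<\alpha/2$ such that the first $s=\floor{\de N}$ Taylor coefficients of that function are at most $e^{-2\ep N}$. In the four cases, define $\tilde Q$, $d$ and $l$ as follows.
\begin{enumerate}[label=(\arabic*)]
\item Delete the lowest $s$ terms of $Q$ and divide by $z^s$. Put $d=n-s$, $l=m+n_*-s$.
\item Delete the terms of $Q$ of degree above $n-s$. Put $d=n-s$, $l=m+n_*$.
\item Take $\tilde Q=Q$, $d=n$, $l=m+n_*-s$.
\item Take $\tilde Q=Q$, $d=n$, $l=m+n_*$.
\end{enumerate}
In every case $\|\tilde Q\|_\T\ge1/2$, which forces $d\ge0$. Also $\tilde Q\in\cP_d$, and the coefficients of $\tilde Q\tilde F$ with index in $(l,l+d+s-n_*]$ are at most $e^{-\ep N}$. This contradicts Lemma \ref{L:gap}, and proves the claim.

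The first two limits give $\frac1N\log|Q|\to\beta\log^+|z|$. The third gives $\frac1N\log|\tilde P|\to\alpha\log|z|$ outside $\overline\D$. The hypothesis implies that $\tilde F\not\equiv0$, so $\frac1N\log|Q\tilde F|\to0$ in $\D$. Since $z^{N+1}H$ is exponentially small on compact subsets of $\D$, we get $\frac1N\log|\tilde P|\to\alpha\log^+|z|$. Thus $\frac1NZ(P)\to\alpha\lambda$ and $\frac1NZ(Q)\to\beta\lambda$. The convergence is weak, since the total masses are at most $m/N$ and $n/N$. In particular the common zero at $0$ has order $o(N)$, and (i) follows. Part (ii) follows from Lemma \ref{L:cap} and the identity $F-P/Q=z^{N+1}H/(BQ)$.
\end{proof}

\subsection{General compact sets}

A dilation reduces everything to capacity $1$. Let $\cO$ be the countable family of finite unions of closed dyadic squares that have capacity at least $1$. We call $D(z_0,2t)$ a \textbf{rational disc} if $z_0\in\mathbb Q+i\mathbb Q$ and $t\in\mathbb Q\cap(0,1)$. The following property takes the place of the hypothesis of Theorem \ref{T:det-table}.

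\begin{definition}\label{D:full}
The functional $L$ has \textbf{full rank} if for every $\Om\in\cO$, every rational disc $D(z_0,2t)\subset\Om$ and every rational $\ep\in(0,1)$, there is a sequence $\omega_N\to0$ for which the following holds when $N$ is large. Let $0\le s\le N$, $1\le\ell\le N$ and $1\le M\le e^N$, and suppose that $|L(v)|\le M\|v\|_\Om$ for $v\in\cP_{4N}$. If $W$ is a subspace of $(z-z_0)^s\cP_{\ell-1}$ with
\begin{equation}\label{E:W}
|L(wv)|\le e^{-2\ep N}\|w\|_\Om\|v\|_\Om\qquad\text{for all }w\in W,\ v\in\cP_{\ell-1},
\end{equation}
then
\begin{equation}\label{E:full}
\ep\,\frac{\dim W}N\le\frac{\log M}N+\frac{s^2}{N^2}\log\frac1t+4\log\capa\Om+\omega_N.
\end{equation}
\end{definition}

It is important that the cost of the factor $(z-z_0)^s$ is quadratic in $s$. This is what will keep poles out of the interior of $\hat K$.

\begin{theorem}\label{T:det}
Suppose that $L$ has full rank, that $\capa K=1$, and that $Y\subset\N$ is infinite. Suppose that for each $\Om\in\cO$ containing $\hat K$ in its interior,
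\begin{equation}\label{E:bound}
|L(v)|\le e^{o(n)}\|v\|_\Om\qquad\text{for all }v\in\cP_{8n},\text{ as }n\to\infty\text{ in }Y.
\end{equation}
Then $\frac1nZ(Q_n)\to\mu_K$ along $Y$, for any solutions $Q_n$ of \eqref{E:pade-inf}. If $f$ extends holomorphically to $U(K)\cup\{\infty\}$, then \eqref{E:bound} holds with $Y=\N$, and so does \eqref{E:rate}.
\end{theorem}

\begin{proof}
In the holomorphic case $L(v)=\frac1{2\pi i}\int_{\partial\Om}vf\,dz$, which gives \eqref{E:bound}. It is enough to prove the conclusions along a subsequence of any given subsequence of $Y$, so we pass to subsequences freely.

\medskip

\textbf{Step 1: Choosing the norms.} Take a decreasing sequence of neighbourhoods of $\hat K$ in $\cO$, with intersection $\hat K$. Their capacities tend to $1$. Let $\Om_n$ run through this sequence, and write $\|\cdot\|_n$ for the norm on $\Om_n$. Fix $R$ with $\Om_n\subset D(0,R/2)$ for all $n$. Only countably many discs and values of $\ep$ occur in Definition \ref{D:full}. So if $\Om_n$ decreases slowly enough, then \eqref{E:fekete}, \eqref{E:bound}, and \eqref{E:full} with $N=2n$ give the following.
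\begin{enumerate}[label=(\alph*)]
\item $|L(v)|\le e^{o(n)}\|v\|_n$ for $v\in\cP_{8n}$.
\item Fix a rational $\ep\in(0,1)$ and a rational disc $D(z_0,2t)\subset\hat K$. If $s,\ell\le2n$ and $W\subset(z-z_0)^s\cP_{\ell-1}$ is a subspace with $|L(wv)|\le e^{-\ep n}\|w\|_n\|v\|_n$ for all $w\in W$ and $v\in\cP_{\ell-1}$, then
$$
\dim W\le\frac{2s^2\log(1/t)}{\ep n}+o(n).
$$
For $s=0$ no disc is needed.
\item The Fekete polynomials $T_j$ of $\Om_n$ satisfy $\|T_j\|_n\le e^{o(n)}$, uniformly for $j\le2n$.
\item In the holomorphic case, $\int_{\partial\Om_n}|f|\,|dz|\le e^{o(n)}$.
\end{enumerate}
On any compact subset of $U(K)\cup\{\infty\}$, the function $\log|T_j|-jg$ is harmonic for large $n$. It vanishes at $\infty$, and it is at most $o(n)$ by (c) and \eqref{E:BW}. By Harnack's inequality,
\begin{equation}\label{E:T}
|T_j|=e^{jg+o(n)}\qquad\text{locally uniformly in }U(K),\text{ for }j\le2n.
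\end{equation}

\textbf{Step 2: Normalizing $Q_n$.} If we scale so that $\|Q_n\|_\T=1$, then along a subsequence $\frac1n\log|Q_n|$ converges to a subharmonic function $u\not\equiv-\infty$ with $u\le\log^+|z|\le g+C$. After multiplying $Q_n$ by a factor $e^{cn}$, we may assume that
$$
\esssup(u-g)=0.
$$
Then $u\le g$ everywhere. Our goal is to prove that $u=g$.

Irregular points of $K$ may make $\|Q_n\|_n$ exponentially large, and we correct for this. For $\eta>0$, the set $I=\{x\in\hat K:g(x)\ge\eta\}$ is compact and polar. If it is not empty, there is a monic polynomial $h$ with zeros in $I$ such that $\frac1{\deg h}\log|h|\le-\eta^{-2}$ on $I$. If it is empty, let $h$ be any monic linear polynomial with a zero in $K$. For small $\eta$ we then have $u+\frac\eta{\deg h}\log|h|\le C\eta$ on $\hat K$, with $C$ independent of $\eta$. Hartogs' lemma gives
$$
\limsup\tfrac1n\log\|h^{\floor{\eta n/\deg h}}Q_n\|_n\le C\eta.
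$$
Letting $\eta\to0$ slowly, we obtain monic polynomials $r_n$ of degree $o(n)$, with zeros in $\hat K$, such that $Q=r_nQ_n$ satisfies $\|Q\|_n\le e^{o(n)}$. We still have $\frac1n\log|Q|\to u$. Setting $n^\pm=n\pm\deg r_n$, we have
\begin{equation}\label{E:orth}
Q\in\cP_{n^+},\qquad L(Qv)=0\quad\text{for }v\in\cP_{n^--1}.
\end{equation}

\textbf{Step 3: No excess orthogonality.} Fix a rational $\ep\in(0,1)$ and, if one is needed, a rational disc $D(z_0,2t)\subset\hat K$. For small $\de>0$ put $s=\floor{\de n}$ and $k=\floor{s/3}$. We claim that when $\de$ is small enough, there cannot be infinitely many $n$ with $d\le n^+$, $s'\in\{0,s\}$ and $\tilde Q\in(z-z_0)^{s'}\cP_d$ such that
\begin{equation}\label{E:excess}
\|Q-\tilde Q\|_n\le e^{-\ep n}\qquad\text{and}\qquad|L(\tilde Qv)|\le e^{-\ep n+o(n)}\|v\|_n\quad\text{for }v\in\cP_{d+2k}.
\end{equation}
Indeed, for small $\de$, Lemma \ref{L:product} gives $\|Qh\|_n\ge e^{-\ep n/4}\|h\|_n$ for all $h\in\cP_k$. Hence $\|\tilde Qh\|_n\ge\frac12e^{-\ep n/4}\|h\|_n$. For $v\in\cP_{d+k}$ we apply \eqref{E:excess} to $hv$ and get
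$$
|L(\tilde Qhv)|\le e^{-\ep n/2}\|\tilde Qh\|_n\|v\|_n.
$$
The space $W=\tilde Q\cP_k\subset(z-z_0)^{s'}\cP_{d+k}$ has dimension $k+1$. So (b) gives $\de/3\le C\de^2/\ep$, where $C$ depends only on the disc. This is false for small $\de$.

By (a) and \eqref{E:orth}, the second condition in \eqref{E:excess} follows from the first whenever $d\le n^+-s$.

\medskip

\textbf{Step 4: The limit is $g$.} Suppose that $u\ne g$ at some point of $U(K)$. By the maximum principle, $u-g\le-4\ep$ on $|z|=R$ for some rational $\ep\in(0,1)$. Divide $Q$ by $T=T_{n-s+1}$, writing $Q=Th+\tilde Q$ with $\tilde Q\in\cP_{n-s}$. Then
$$
h(z)=\frac1{2\pi i}\int_{|\zeta|=R}\frac{Q(\zeta)}{T(\zeta)}\frac{d\zeta}{\zeta-z}\qquad\text{for }|z|<R.
$$
If $\de$ is small, Hartogs' lemma and \eqref{E:T} give $|Q/T|\le e^{-2\ep n}$ on this circle. By (c), $\|Q-\tilde Q\|_n\le e^{-\ep n}$. This contradicts Step 3, with $d=n-s$ and $s'=0$.

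Next suppose that $u<0=g$ at some point of $\Int\hat K$. Then $u\le-4\ep$ on some rational disc $D(z_0,2t)\subset\hat K$. Obtain $\tilde Q$ by deleting the first $s$ terms of the Taylor expansion of $Q$ at $z_0$. Hartogs' lemma and Cauchy's estimates give $\|Q-\tilde Q\|_n\le C^se^{-3\ep n}$, which is at most $e^{-\ep n}$ for small $\de$. This contradicts Step 3, with $d=n^+-s$ and $s'=s$.

So $u=g$ off $\partial\hat K$. By upper semicontinuity $u\ge0$ on $\partial\hat K$, where $g=0$ outside a polar set. Hence $u=g$ almost everywhere. Therefore $\frac1nZ(Q_n)\to\mu_K$ vaguely, and also weakly, since the masses are at most $1$.

\medskip

\textbf{Step 5: The error.} Now let $f$ be holomorphic in $U(K)$, and put $H=r_n(Q_nf-P_n)$. For $T=T_{n^-}$ the function $TH$ vanishes at infinity. So
$$
T(z)H(z)=\frac1{2\pi i}\int_{\partial\Om_n}\frac{(TQf)(\zeta)}{z-\zeta}\,d\zeta\qquad\text{for }z\notin\Om_n.
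$$
By (c), (d) and \eqref{E:T}, $|H|\le e^{-ng+o(n)}$ locally uniformly in $U(K)$. Suppose that some subsequential limit of $\frac1n\log|H|$ differs from $-g$. By the maximum principle it is at most $-g-4\ep$ on $|z|=R$, for some rational $\ep\in(0,1)$. For small $\de$ and $v\in\cP_{n+s}$, \eqref{E:BW} then gives
$$
|L(Qv)|=\Big|\frac1{2\pi i}\int_{|z|=R}Hv\,dz\Big|\le e^{-\ep n}\|v\|_n.
$$
This contradicts Step 3, with $\tilde Q=Q$, $d=n^+$ and $s'=0$. Thus $\frac1n\log|H|\to-g$ and $\frac1n\log|Q|\to g$ in $L^1_{loc}(U(K))$. As $f-\pi_n=H/Q$, Lemma \ref{L:cap} gives \eqref{E:rate}.
\end{proof}

\section{Sufficiency}\label{S:suff}

\subsection{Small singular values}

The next theorem is the main probabilistic estimate. Write $A^{i,j}$ for the upper left $i\times j$ corner of a matrix $A$. An empty determinant equals $1$.

\begin{theorem}\label{T:matrix}
Fix $\theta>0$, and let $N$ be sufficiently large in terms of $\theta$. Let $A$ be a random complex $N\times2N$ matrix, and let $0\le n_0\le N$, $\rho_i\in(0,1]$ and $\eta\in[e^{-N},1]$. Suppose that whenever $i>n_0$ and $j\ge i$, the entry $A_{ij}$ is $(\rho_i,\theta)$-spread given the other entries of $A^{i,j}$.

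Then with probability at least $1-Ne^{-\theta\sqrt N/4}$, the following holds for all $n_0\le n\le N$ and $1\le M\le e^N$. If all entries of $A$ have modulus at most $M$, and $A^{n,n}$ has $\kappa$ singular values that are at most $\eta$, then
$$
\kappa\log\frac1\eta\le n\log M-\log|\det A^{n_0,n_0}|+\sum_{n_0<i\le n}\log\frac1{\rho_i}+6N^{7/4}.
$$
\end{theorem}

\begin{proof}
Define
$$
V(i,j)=\tfrac12\log\det\big(I+\eta^{-2}(A^{i,j})^*A^{i,j}\big),\qquad X(i,j)=V(i,j)-V(i-1,j),
$$
with $V=0$ when $i=0$ or $j=0$. We need two deterministic properties of $V$.

\medskip

\textbf{Monotonicity.} Let $x$ be the last row of $A^{i,j}$, and let $S=\eta^2I+(A^{i-1,j})^*A^{i-1,j}$. Then
$$
e^{2X(i,j)}-1=xS^{-1}x^*=\sup_{y\in\C^j}\big(2\operatorname{Re}(xy)-y^*Sy\big).
$$
Restricting the supremum to vectors with $y_j=0$ gives the same expression for $j-1$. Hence $X(i,j)$ is nonnegative and nondecreasing in $j$. Since $S\ge\eta^2I$, we also have $X\le3N$ when all entries are at most $e^N$. Transposing $A$ does not change the determinant. So adding a column also increases $V$, and by at most $3N$ under the same bound on the entries.

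\medskip

\textbf{The corner entry.} The Cauchy--Binet formula gives
$$
e^{2V(i,j)}=\sum_{|I|=|J|}\eta^{-2|I|}|\det A_{I,J}|^2,
$$
where the sum is over all square submatrices of $A^{i,j}$. Keep only the terms with $i\in I$ and $j\in J$. Each such minor is an affine function of $A_{ij}$, and its slope is the minor obtained by deleting row $i$ and column $j$. So these terms add up to a nonnegative quadratic function of $A_{ij}$ with leading term $\eta^{-2}e^{2V(i-1,j-1)}|A_{ij}|^2$. Completing the square, we get
\begin{equation}\label{E:corner}
\Gamma(i,j):=V(i,j)-V(i-1,j-1)\ge\log\frac{|A_{ij}-z_{ij}|}\eta,
\end{equation}
where $z_{ij}$ is a function of the other entries of $A^{i,j}$.

\medskip

\textbf{Bad cells are rare.} Set
$$
\Gamma^-(i,j)=X(i,j-1)+V(i-1,j)-V(i-1,j-1).
$$
This quantity does not involve $A_{ij}$. By monotonicity,
\begin{equation}\label{E:jump}
\Gamma^-(i,j)\ge0\qquad\text{and}\qquad\Gamma(i,j)-\Gamma^-(i,j)=X(i,j)-X(i,j-1)\ge0.
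\end{equation}
For $i>n_0$ and $j\ge i$, call the cell $(i,j)$ \textbf{bad} if $\Gamma^-(i,j)<\log(\rho_i/\eta)-N^{3/4}$. Call it \textbf{successful} if $|A_{ij}-z_{ij}|\ge\rho_i$. By \eqref{E:corner} and \eqref{E:jump}, $X(i,\cdot)$ jumps by more than $N^{3/4}$ at every cell that is both bad and successful. So when all entries are at most $e^N$, each row has at most $3N^{1/4}$ such cells.

Fix a row $i$, and let $\mathcal G_j$ be generated by the entries of $A^{i,j}$ other than $A_{ij}$. These $\sigma$-algebras increase with $j$. Whether $(i,j)$ is bad is determined by $\mathcal G_j$. Whether it is successful is determined by $\mathcal G_{j+1}$, and success has conditional probability at least $\theta$ given $\mathcal G_j$. Let $b$ be the number of bad cells in the row, and $b'$ the number of those that are successful. Conditioning successively gives
$$
\E\big[2^{-b'}(1-\theta/2)^{-b}\big]\le1.
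$$
By Markov's inequality, $\p(b\ge\sqrt N,\ b'\le3N^{1/4})\le e^{-\theta\sqrt N/4}$ for large $N$. Discard these events for all rows. On what remains, if the entries are at most $e^N$, there are at most $N^{3/2}$ bad cells in total.

\medskip

\textbf{Summing along a diagonal.} In that case there is an integer $0\le d\le N^{3/4}$ such that the diagonal $j=i+d$ contains at most $N^{3/4}$ bad cells. At a cell which is not bad, $\Gamma\ge\log(\rho_i/\eta)-N^{3/4}$. At a bad cell, $\Gamma\ge0\ge\log(\rho_i/\eta)-N$. Therefore
$$
V(n,n+d)\ge V(n_0,n_0+d)+\sum_{n_0<i\le n}\log\frac{\rho_i}\eta-2N^{7/4}.
$$
Moreover,
$$
V(n_0,n_0+d)\ge V(n_0,n_0)\ge\log|\det A^{n_0,n_0}|+n_0\log\frac1\eta.
$$
On the other hand, the singular values of $A^{n,n}$ are at most $NM$, and $\kappa$ of them are at most $\eta$. Hence
$$
V(n,n+d)\le V(n,n)+3Nd\le(n-\kappa)\log\frac{2NM}\eta+\kappa+3N^{7/4}.
$$
Comparing the upper and lower bounds proves the theorem.
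\end{proof}

\subsection{Power series}

\begin{proof}[Proof of sufficiency in Theorem \ref{T:table}]
By \eqref{E:as} and the Borel--Cantelli lemma, $\log^+|\xi_j|=o(j)$ almost surely. Let $B$ be the deterministic polynomial formed from the poles of $F_0$, and write $BF=\sum c_jz^j$ as in Theorem \ref{T:det-table}. Then $c_j$ equals $\xi_j$ plus a function of $\xi_0,\dots,\xi_{j-1}$. So there are $\rho\le1$ and $\theta$ such that every $c_j$ with $j\ge0$ is $(\rho,\theta)$-spread given the earlier ones. In particular, there is almost surely a first index $j_0$ with $c_{j_0}\ne0$.

Reversing the columns of $\cT_{m,n}$ gives $A^{n,n}$, where $A_{ij}=c_{m-n-1+i+j}$. The hypothesis of Theorem \ref{T:matrix} holds for $A$ whenever $m-n+1+2n_0\ge0$. Apply the theorem with $\eta=e^{-\ep N}$, for rational $\ep\in(0,1)$, to all such triples $m,n,n_0\le N$. The failure probabilities are summable. So almost surely its conclusion holds for all these triples once $N$ is large.

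Given $m\ge\sqrt N\ge j_0$, use $n_0=\max(0,j_0+n-m)$. Then $A^{n_0,n_0}$ vanishes above its antidiagonal and equals $c_{j_0}$ on it, so $|\det A^{n_0,n_0}|=|c_{j_0}|^{n_0}\ge e^{-O(N)}$. We may take $M=e^{o(N)}$, and we get $\kappa\ep N=o(N^2)$. This is the hypothesis of Theorem \ref{T:det-table}.
\end{proof}

\subsection{General compact sets}

\begin{prop}\label{P:full}
Under the hypothesis of Theorem \ref{T:general} with $\gamma=1$, the functional $L$ almost surely has full rank.
\end{prop}

\begin{proof}
Fix $\Om$, $D(z_0,2t)$ and $\ep$ as in Definition \ref{D:full}, and let $s\le N$. We use a weighted Leja basis. Having chosen $x_1,\dots,x_{i-1}$, let $x_i\in\partial\Om$ maximize the modulus of $(z-z_0)^s\prod_{l<i}(z-x_l)$ on $\Om$. Call the maximum $\beta_i$, and let $e_i$ be this polynomial divided by $\beta_i$. Since $\capa\Om\ge1$, we have $\beta_i\ge1$. Also
$$
\prod_{i\le\ell}\beta_i=\prod_{i\le\ell}|x_i-z_0|^s\prod_{l<i\le\ell}|x_i-x_l|.
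$$
To bound this product when $s\ge1$, adjoin to $x_1,\dots,x_\ell$ the $s$ roots $y_1,\dots,y_s$ of $(z-z_0)^s=t^s$. These lie in $\Om$. Since $|x_i-z_0|\ge2t$,
$$
\prod_l|x_i-y_l|\ge\tfrac12|x_i-z_0|^s,\qquad\text{and}\qquad\prod_{l<l'}|y_l-y_{l'}|\ge t^{s^2}.
$$
Now apply \eqref{E:vdm} to all $\ell+s\le2N$ points. Uniformly in $0\le s\le N$ and $\ell\le N$, this gives
\begin{equation}\label{E:beta}
\sum_{i\le\ell}\log\beta_i\le s^2\log\frac1t+2N^2\log\capa\Om+o(N^2).
\end{equation}

Let $T_j$ be the Fekete polynomials of $\Om$, put $v_j=T_{j-1}/\|T_{j-1}\|_\Om$, and consider the $N\times2N$ matrix $A_{ij}=L(e_iv_j)$. The polynomial $e_iv_j$ has degree $J=s+i+j-2$. So $A_{ij}$ equals $c_J/(\beta_i\|T_{j-1}\|_\Om)$ plus a function of $c_0,\dots,c_{J-1}$. Every other entry of $A^{i,j}$ is a function of $c_0,\dots,c_{J-1}$. By \eqref{E:fekete} and the assumption $\gamma_j^{1/j}\to1$, Theorem \ref{T:matrix} applies with $n_0=0$, $\eta=e^{-\ep N}$ and
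$$
\rho_i=\beta_i^{-1}(\capa\Om)^{-2N}e^{-o(N)}\le1.
$$
By the Borel--Cantelli lemma, its conclusion almost surely holds for all large $N$ and all $s\le N$.

Let $M$ and $W$ be as in Definition \ref{D:full}. Then $|A_{ij}|\le M$. If $w=\sum_{i\le\ell}\alpha_ie_i\in W$, then $\|w\|_\Om\le\sqrt N|\alpha|$, where $|\alpha|$ is the Euclidean norm. So \eqref{E:W} gives
$$
|\alpha A^{\ell,\ell}|\le Ne^{-2\ep N}|\alpha|\le\eta|\alpha|.
$$
Thus $A^{\ell,\ell}$ has at least $\dim W$ singular values that are at most $\eta$. Theorem \ref{T:matrix} and \eqref{E:beta} now give \eqref{E:full}. Only countably many choices of $\Om$, of the disc and of $\ep$ are involved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:general}]
By dilation we may assume $\gamma=1$. Work on the event that $L$ has full rank, and let $K$ be any set as in the theorem. The union $K'$ of $\hat K$ and the poles of $f$ is compact. It differs from $\hat K$ by a countable set, so it has the same capacity, equilibrium measure and Green function as $K$. Cancelling a common factor of $P_n$ and $Q_n$ preserves \eqref{E:pade-inf}. So Theorem \ref{T:det} for $K'$ gives $\frac1n\Pi(\pi_n)\to\mu_K$, and \eqref{E:rate} in $U(K')$. The finitely many poles in a compact subset of $U(K)$ can be covered by discs whose union has arbitrarily small capacity. Hence \eqref{E:rate} holds in $U(K)$.

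For the zeros we pass to $1/f$. Almost surely there is a first nonzero coefficient $c_{j_0}$. Condition on $j_0$ and $c_{j_0}$, and put $h=j_0+1$. Write
$$
1/f=S-\tilde f,\qquad\tilde f=\sum_{j\ge0}\tilde c_jz^{-j-1},
$$
where $S$ is a polynomial of degree $h$. Expanding the reciprocal shows that $\tilde c_j$ equals $c_{j+2h}/c_{j_0}^2$ plus a function of $c_0,\dots,c_{j+2h-1}$. So under the conditional law, $\tilde f$ satisfies the hypothesis of Proposition \ref{P:full}, and its functional almost surely has full rank. Whenever $f$ is meromorphic in $U(K)$, so is $\tilde f$. For $n\ge h$, \eqref{E:pade-inf} shows that $P_n$ is a nonzero element of $\cP_{n-h}$ and that
$$
P_n\tilde f-(P_nS-Q_n)=O(z^{-(n-h)-1}).
$$
Thus $P_n$ is a Pad\'e denominator of order $n-h$ for $\tilde f$. Theorem \ref{T:det}, applied to the union of $\hat K$ and the poles of $\tilde f$, gives $\frac1nZ(P_n)\to\mu_K$.
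\end{proof}

\begin{proof}[Proof of sufficiency in Theorems \ref{T:as} and \ref{T:p}]
Assume $\capa K=1$, and let $L_0$ be the functional of $f_0$. From \eqref{E:f},
\begin{equation}\label{E:L}
L(v)=L_0(v)+\sum_{j\le\deg v}\xi_j\int v\overline{p_j}\,d\tau.
\end{equation}
So $c_j$ equals $\xi_j/a_j$ plus a function of $\xi_0,\dots,\xi_{j-1}$. By regularity, the coefficients satisfy the hypothesis of Theorem \ref{T:general} with $\gamma=1$. In particular, $L$ almost surely has full rank.

For $T\in\cP_j$, orthogonality gives
\begin{equation}\label{E:second}
T(z)q_j(z)=\int\frac{T(x)\overline{p_j(x)}}{z-x}\,d\tau(x).
\end{equation}
Take $T$ to be the Fekete polynomial of $K$ of degree $j$. As in \eqref{E:T}, we get $|q_j|\le e^{-jg+o(j)}$ locally uniformly in $U(K)$. Under \eqref{E:as} we have $\log^+|\xi_j|=o(j)$ almost surely, so $\sum\xi_jq_j$ converges to a holomorphic function in $U(K)\cup\{\infty\}$. Theorem \ref{T:general} now gives all the conclusions of Theorem \ref{T:as}.

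Under \eqref{E:prob}, a union bound shows that $\frac1n\max_{j\le8n}\log^+|\xi_j|\to0$ in probability. So every subsequence has a further subsequence $Y$ along which this holds almost surely. By \eqref{E:L}, the bound \eqref{E:bound} then holds along $Y$ for the union of $\hat K$ and the poles of $f_0$. Theorem \ref{T:det} gives almost sure convergence along $Y$. This proves convergence in probability.
\end{proof}

\section{Necessity}\label{S:nec}

We show that a single dominant coefficient, suitably placed, expels half of the poles from any given disc. Let $f$ be given by \eqref{E:f}. For $c>0$, let $\mathcal E_{n,c}$ be the event that for some $j\in[n,3n/2]$,
$$
|\xi_j|\ge e^{cn}\max(1,|\xi_i|)\qquad\text{for all }i<2n,\ i\ne j.
$$

\begin{lemma}\label{L:escape}
For every $R>0$ there is $c>0$ such that, for large $n$, on the event $\mathcal E_{n,c}$ the approximant $\pi_n$ has at most $n/2$ poles in $D(0,R)$.
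\end{lemma}

\begin{proof}
Fix $R_0\ge2$ so that $K$ and the poles of $f_0$ lie in $D(0,R_0/2)$. We may assume $R\ge R_0$. Below, $C$ may depend on $R$, but not on $n$ or $c$. By \eqref{E:second} with $T=p_j$, for $|z|\ge R_0$ we have
$$
\operatorname{Re}\big(zp_j(z)q_j(z)\big)=\int\operatorname{Re}\frac1{1-x/z}\,|p_j(x)|^2\,d\tau(x)\ge\frac23.
$$
So $p_j$ and $q_j$ have no zeros in $|z|\ge R_0$. On $|z|=R_0$ this gives $|p_j|\le a_j(2R_0)^j$, and hence $|q_j|\ge C^{-n}$.

The approximant $\pi_n$ is unchanged if we drop the terms $\xi_iq_i$ with $i\ge2n$. What remains of $f$ equals $\xi_j(q_j+\phi)$, where $|\phi|\le Cne^{-cn}$ on $|z|=R_0$. Scale $Q_n$ to have maximum modulus $1$ on this circle. Let $\psi$ be the part of the Laurent series of $Q_n\phi$ formed by the powers $z^{-1},\dots,z^{-n}$. Then $|\psi|\le Cn^2e^{-cn}$ on the circle. Since $j\ge n$, the function $Q_nq_j$ vanishes at infinity. So \eqref{E:pade-inf} says that $Q_nq_j+\psi=O(z^{-n-1})$, that is,
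$$
Q_n=-\psi/q_j+O(z^{j-n}).
$$
Cauchy's estimates for $\psi/q_j$ bound the coefficients of $Q_n$ of degree above $j-n$. We obtain $Q_n=Q'+Q''$, where $\deg Q'\le j-n\le n/2$ and $|Q''|\le C^ne^{-cn}$ on $D(0,R+1)$.

For large $c$, the polynomial $Q'$ has norm at least $1/2$ on $D(0,R_0)$. Apply \eqref{E:lower} with radius $R_0$, use $|z-z_l|\ge\big||z|-|z_l|\big|$, and average the logarithm over $|z|\in[R,R+1]$. This produces a circle with radius in $(R,R+1)$ on which $|Q'|\ge C^{-n}$. If $c$ is large enough, Rouch\'e's theorem shows that $Q_n$ has at most $n/2$ zeros inside that circle.
\end{proof}

We use the following two facts about i.i.d.\ sequences, which are Corollary 5.4 and Lemma 5.1 of \cite{D}.

\begin{lemma}\label{L:dominant}
Fix $c>0$.
\begin{enumerate}[label=(\roman*)]
\item Suppose that \eqref{E:prob} fails. Then the probability that some $j\in[N/4,N/2]$ satisfies $|\xi_j|\ge e^{cN}|\xi_i|$ for all $i\le N$, $i\ne j$, does not tend to $0$ as $N\to\infty$.
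\item Suppose that \eqref{E:prob} holds and \eqref{E:as} fails. Then almost surely there are infinitely many $N$ such that $|\xi_{\floor{N/2}}|\ge e^{(c+1)N}$ and $|\xi_i|<e^N$ for all other $i\le N$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of necessity in Theorems \ref{T:table}, \ref{T:as} and \ref{T:p}]
Choose $R$ with $K\subset D(0,R)$, and let $c$ be given by Lemma \ref{L:escape}.

Suppose that \eqref{E:prob} fails. There is $c_*>0$ such that, with probability tending to $1$, at least two of $|\xi_0|,\dots,|\xi_N|$ exceed $c_*$. When this happens, an index that dominates as in Lemma \ref{L:dominant}(i) is unique, and $|\xi_j|\ge c_*e^{cN}$. By exchangeability, every index in $[0,N]$ is equally likely to be the dominant one. Taking $n=\floor{N/2}$, we conclude that $\p(\mathcal E_{n,c})$ does not tend to $0$. By Lemma \ref{L:escape}, $\frac1n\Pi(\pi_n)$ does not converge to $\mu_K$ in probability. So it does not converge to $\mu_K$ almost surely either.

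Suppose instead that \eqref{E:prob} holds and \eqref{E:as} fails. Lemma \ref{L:dominant}(ii), with $n=\lceil N/3\rceil$, shows that almost surely $\mathcal E_{n,c}$ occurs for infinitely many $n$. By Lemma \ref{L:escape}, the probability that $\frac1n\Pi(\pi_n)\to\mu_K$ is zero.

Finally, let $F$ be as in Theorem \ref{T:table}. The series $f(z)=F(1/z)-F(0)$ has the form \eqref{E:f}, with $\tau=\lambda$ and random coefficients $\xi_1,\xi_2,\dots$. Its approximants are $\pi_n(z)=[n/n](1/z)-F(0)$. Since $\lambda$ is invariant under $z\mapsto1/z$, the last assertion of Theorem \ref{T:table} follows from Theorem \ref{T:as}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba1} P.~Barone, On the distribution of poles of Pad\'e approximants to the $Z$-transform of complex Gaussian white noise, \emph{J. Approx. Theory} 132 (2005).

\bibitem{Ba2} P.~Barone, On the universality of the distribution of the generalized eigenvalues of a pencil of Hankel random matrices, \emph{Random Matrices Theory Appl.} 2 (2013).

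\bibitem{BBL} T.~Bayraktar, T.~Bloom and N.~Levenberg, Random polynomials in several complex variables, arXiv:2112.00880.

\bibitem{Be} D.~Bessis, Pad\'e approximations in noise filtering, \emph{J. Comput. Appl. Math.} 66 (1996).

\bibitem{BP} D.~Bessis and L.~Perotti, Universal analytic properties of noise: introducing the $J$-matrix formalism, \emph{J. Phys. A} 42 (2009).

\bibitem{BD} T.~Bloom and D.~Dauvergne, Asymptotic zero distribution of random orthogonal polynomials, \emph{Ann. Probab.} 47 (2019).

\bibitem{D} D.~Dauvergne, A necessary and sufficient condition for convergence of the zeros of random polynomials, arXiv preprint (2019).

\bibitem{DV} S.~Dostoglou and P.~Valettas, On the clustering of Pad\'e zeros and poles of random power series, arXiv preprint (2024).

\bibitem{F} M.~Froissart, Approximation de Pad\'e: application \`a la physique des particules \'el\'ementaires, \emph{RCP 25}, vol.~9, CNRS, Strasbourg, 1969.

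\bibitem{GP} J.~Gilewicz and M.~Pindor, Pad\'e approximants and noise: rational functions, \emph{J. Comput. Appl. Math.} 105 (1999).

\bibitem{GR} A.~A.~Gonchar and E.~A.~Rakhmanov, Equilibrium distributions and the rate of rational approximation of analytic functions, \emph{Mat. Sb.} 134 (1987).

\bibitem{GGT} P.~Gonnet, S.~G\"uttel and L.~N.~Trefethen, Robust Pad\'e approximation via SVD, \emph{SIAM Rev.} 55 (2013).

\bibitem{H} L.~H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1983.

\bibitem{IZ} I.~Ibragimov and D.~Zaporozhets, On distribution of zeros of random polynomials in complex plane, in \emph{Prokhorov and Contemporary Probability Theory}, Springer, 2013.

\bibitem{KZ} Z.~Kabluchko and D.~Zaporozhets, Asymptotic distribution of complex zeros of random analytic functions, \emph{Ann. Probab.} 42 (2014).

\bibitem{L} D.~S.~Lubinsky, Divergence of complex rational approximations, \emph{Pacific J. Math.} 108 (1983).

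\bibitem{N} J.~Nuttall, The convergence of Pad\'e approximants of meromorphic functions, \emph{J. Math. Anal. Appl.} 31 (1970).

\bibitem{Pol} G.~P\'olya, \"Uber gewisse notwendige Determinantenkriterien f\"ur die Fortsetzbarkeit einer Potenzreihe, \emph{Math. Ann.} 99 (1928).

\bibitem{Pom} Ch.~Pommerenke, Pad\'e approximants and convergence in capacity, \emph{J. Math. Anal. Appl.} 41 (1973).

\bibitem{Rak} E.~A.~Rakhmanov, On the convergence of Pad\'e approximants in classes of holomorphic functions, \emph{Mat. Sb.} 112 (1980).

\bibitem{R} T.~Ransford, \emph{Potential Theory in the Complex Plane}, Cambridge University Press, 1995.

\bibitem{SSS} A.~Sah, J.~Sahasrabudhe and M.~Sawhney, The limiting spectral law for sparse iid matrices, arXiv preprint (2023).

\bibitem{S} H.~Stahl, The convergence of Pad\'e approximants to functions with branch points, \emph{J. Approx. Theory} 91 (1997).

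\end{thebibliography}

\end{document}
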